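\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{examples}[thm]{Examples}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
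\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}

\title{Aliasing and diffusion matrix estimation for non-reversible diffusions observed at low frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The aliasing problem is solved for non-degenerate, possibly non-reversible diffusions which are sampled at a fixed time distance. The state space is either compact, or the irreversible part of the drift satisfies a growth condition whose exponent is sharp. We prove that the diffusion matrix is always identified and determine all drifts that produce the same observations. In particular, a diffusion on a closed manifold is identified if and only if it has no continuous symmetry. The proof extends the spectral approach for L\'evy processes to non-normal transition operators. It also yields an estimator of the state-dependent diffusion matrix of a jump diffusion on the torus which is minimax optimal up to a factor $\log\log n$.
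\end{abstract}

\section{Introduction}

Whether a continuous-time model can be recovered from data sampled at a fixed distance $\Delta>0$ has been a concern in statistics and econometrics since the work of Phillips \cite{Ph}. A stationary Markov process with generator $L$, observed at times $0,\Delta,2\Delta,\dots$, reveals only its marginal law and its transition operator $P=e^{\Delta L}$. Since an operator has many logarithms, different generators may produce the same data. This is the \emph{aliasing problem}. For Ornstein--Uhlenbeck processes it reduces to a question on matrices, and both the drift and the diffusion matrix can be aliased, see \cite{Ph,HSa,KR}. Hansen and Scheinkman \cite{HS} observed that there is no aliasing among reversible processes, because a positive operator has only one self-adjoint logarithm.

The non-parametric theory for low-frequency observations of diffusions is built on reversibility. Scalar diffusions on an interval are automatically reversible; their identification and optimal estimation are treated in \cite{HST,GHR}. In several dimensions, Gugushvili and Spreij \cite{GS} consider gradient drifts, and Nickl \cite{Ni} proves identification, stability and convergence rates for reflected diffusions with the self-adjoint generator $\dv(f\nabla\,\cdot\,)$. Koskela, Span\`o and Jenkins \cite{KSJ} allow for general drifts and jumps, and impose identifiability as a hypothesis. In dimension $d\ge2$ reversibility is a severe restriction, as it excludes any circulation in the drift. Without it, to our knowledge, it has remained open whether the drift or the diffusion matrix is identified, even for smooth coefficients on the two-dimensional torus.

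We answer both questions for all smooth non-degenerate diffusions on compact manifolds, with co-normal reflection if there is a boundary, and for mean-reverting diffusions on $\R^d$ under a growth condition. For every $\Delta$ the diffusion matrix is identified by an explicit formula. The drift can be aliased only through a continuous symmetry of the process, and we describe all aliases. The aliasing of diffusion matrices in linear models occurs exactly at the boundary of our growth condition. On the torus the diffusion matrix stays identified in the presence of unknown state-dependent jumps. If their activity index is at most $r\in[1,2)$, it can be estimated with the rate $(\log n)^{-(1-r/2)}\log\log n$, which is optimal up to the last factor.

The starting point is the spectral approach which Belomestny and Trabs \cite{BT} use for the diffusion matrix of a L\'evy process, see also \cite{NR,JR} for dimension one. The diffusion matrix enters only the \emph{real part} of the characteristic exponent, where it dominates the jumps at high frequencies. It is thus obtained by regressing $\log|\varphi(u)|$ on $uu^\top$ for large $u$, where $\varphi$ is the characteristic function of an increment. No branch of the logarithm has to be chosen here, which makes the idea suitable for the aliasing problem. For state-dependent coefficients there is no characteristic exponent, and we replace $\log|\varphi|$ by the operator $\frac12\log(PP^*)$. The product $PP^*$ is known for Markov chains as the multiplicative reversibilisation \cite{Fi}.

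Since $L$ and $L^*$ do not commute, $\log(PP^*)$ differs from $\Delta(L+L^*)$. For fixed $\Delta$ the Baker--Campbell--Hausdorff series is of no use, its terms being differential operators of ever higher order. Our main technical result shows that the difference is nevertheless negligible at high frequencies. Its proof combines two classical tools for non-self-adjoint operators, due to Keldysh and Matsaev, with the operator monotonicity of the logarithm.

Section~\ref{sec:setup} introduces the models. The spectral inequality and the identification results are stated in Section~\ref{sec:id}, the estimator and its rates in Section~\ref{sec:rates}. The limits of the results are discussed in Section~\ref{sec:disc}. The proofs follow in Sections~\ref{sec:proofid} and \ref{sec:proofrates}, and the appendix provides the two classical tools.

\section{Main setup}\label{sec:setup}

Let $M$ be a connected smooth $d$-dimensional manifold, possibly with boundary, and let $M^\circ$ be its interior. One may think of $\R^d$, of the torus $\T^d=\R^d/2\pi\Z^d$ or of the closure of a smooth bounded domain. Vector fields are real and act on functions by $Vf=V\cdot\nabla f$. For a measure $\mu$ with local density $p$ we put $\dv_\mu V=p^{-1}\dv(pV)$.

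A \emph{diffusion model} $(a,\mu,c)$ consists of a smooth positive definite diffusion tensor $a$, a probability measure $\mu$ with smooth positive density, and a smooth vector field $c$ which is tangent to $\partial M$ and satisfies $\dv_\mu c=0$. Its generator is
\[
Lf=\dv_\mu(a\nabla f)+cf .
\]
An equation $\mathrm dX_t=b(X_t)\dd t+\sigma(X_t)\dd B_t$ with smooth coefficients, positive definite $a=\sigma\sigma^\top/2$ and stationary density $p$ has this form with $c=b-p^{-1}\dv(pa)$. The condition $\dv_\mu c=0$ is then the stationary Fokker--Planck equation. The process is reversible if and only if $c=0$.

On the complex Hilbert space $H=L^2(\mu)$ we consider the forms
\[
\fs(f,g)=\int\Gamma(f,g)\dd\mu,\qquad \fk(f,g)=-\int(cf)\,\bar g\dd\mu,\qquad\text{where}\quad\Gamma(f,g)=\sum_{i,j}a_{ij}\,\partial_if\,\partial_j\bar g .
\]
We abbreviate $\fs(f)=\fs(f,f)$, and likewise for other forms. The domain $\cV$ is the closure of $C_c^\infty(M)$ in the norm $(\fs(f)+\|f\|^2)^{1/2}$, where test functions need not vanish on $\partial M$. Let $S\ge0$ be the self-adjoint operator of $\fs$ and put $\|f\|_\theta=\|(1+S)^{\theta/2}f\|$.

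\begin{ass}\label{A}
There are $K,\gamma>0$ and $\theta\in[0,1)$ such that:
\begin{enumerate}
\item $M$ is complete in the distance of the Riemannian metric $a^{-1}$.
\item $S$ has compact resolvent and its eigenvalues $\lambda_1\le\lambda_2\le\dots$ satisfy $1+\lambda_j\ge j^\gamma/K$.
\item $\big\||c|_af\big\|\le K\|f\|_\theta$ for all $f\in\cV$, where $|c|_a^2=c^\top a^{-1}c$.
\end{enumerate}
\end{ass}

By (iii) we have $|\fk(f,g)|\le K\|f\|_1\|g\|_\theta$. Integration by parts and density give $\fk(g,f)=-\overline{\fk(f,g)}$ on $\cV$. Hence $\fs+\fk$ is a non-symmetric Dirichlet form \cite{MR}, and $1\in\cV$ by (i). We denote by $X$ the associated diffusion, started in its invariant law $\mu$, and by $P=e^{\Delta L}$ its transition operator on $H$.

Two models are \emph{aliases} if $(X_0,X_\Delta)$ has the same law under both, that is, if they share $\mu$ and $P$. A model is \emph{identified} if no other model satisfying Assumption~\ref{A}, with whatever constants, is an alias of it.

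\begin{examples}\label{ex:A}\hspace{1em}
\begin{enumerate}
\item \emph{Compact state space.} Every model satisfies Assumption~\ref{A}, with $\gamma=2/d$ and $\theta=0$.
\item \emph{Mean reversion on $\R^d$.} Let $a$ and $a^{-1}$ be bounded and $\mu=e^{-\Psi}\mathrm dx$. Suppose that for some $0\le\beta'<\beta$ and $C>0$
\[
Q:=\tfrac14|\nabla\Psi|^2-\tfrac12\dv\nabla\Psi\ge C^{-1}|x|^{2\beta}-C,\qquad |c(x)|\le C(1+|x|)^{\beta'} .
\]
For $w=fe^{-\Psi/2}$ we have $\int|\nabla f|^2\dd\mu=\int(|\nabla w|^2+Q|w|^2)\dd x$. So $\|f\|_1^2$ dominates a multiple of the form of the Schr\"odinger operator with potential $(1+|x|)^{2\beta}$, whose eigenvalues grow polynomially. This gives (ii), and the L\"owner--Heinz inequality gives (iii) with $\theta=\beta'/\beta$. For Gaussian $\mu$ we have $\beta=1$. If $\beta>1$, the field $c$ may grow linearly.
\end{enumerate}
\end{examples}

The value $\theta=1$ cannot be admitted, as an example of the type studied in \cite{Ph,HSa} shows.

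\begin{example}\label{ex:OU}
Let $\Delta=1$ and consider the Ornstein--Uhlenbeck processes on $\R^2$ with drifts $-B_ix$ and diffusion matrices $a_i$, where
\[
B_1=\begin{pmatrix}3&0\\0&3\end{pmatrix},\quad a_1=\begin{pmatrix}3&0\\0&6\end{pmatrix},\qquad
B_2=\begin{pmatrix}3&-2\pi\\2\pi&3\end{pmatrix},\quad a_2=\begin{pmatrix}3&-\pi\\-\pi&6\end{pmatrix}.
\]
With $\Lambda=\diag(1,2)$ we have $B_i\Lambda+\Lambda B_i^\top=2a_i$ and $e^{-B_i}=e^{-3}I$. Both processes thus have the invariant law $N(0,\Lambda)$ and the transition law $N(e^{-3}x,(1-e^{-6})\Lambda)$, although $a_1\ne a_2$. The first is reversible. In the second $c$ is linear, so that Assumption~\ref{A} holds except that $\theta=1$.
\end{example}

Our second class of models contains jumps. Let $H=L^2(\T^d)$ with the normalised Lebesgue measure and
\begin{equation}\label{eq:jump}
Lf=\dv(a\nabla f)+b\cdot\nabla f+\int_{\R^d}(\delta_zf)\,\kappa(\cdot,z)\,\nu(\mathrm dz),\qquad
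\delta_zf=f(\cdot+z)-f-\mathbf 1_{\{|z|\le1\}}\,z\cdot\nabla f .
\end{equation}
Here $\fs(f,g)=\int\Gamma(f,g)\dd x$ on $\cV=H^1(\T^d)$, and $-\fk$ is the form of the last two terms of $L$. All of $a,b,\kappa,\nu$ are unknown.

\begin{ass}\label{B}
For some $r\in[1,2)$ and $K\ge1$:
\begin{enumerate}
\item $a$ is symmetric and $K$-Lipschitz with $K^{-1}I\le a\le KI$, and $b$ is measurable with $|b|\le K$.
\item $\kappa$ is measurable with values in $[0,1]$ and $K$-Lipschitz in its first argument, and $\int(|z|^r\wedge1)\,\nu(\mathrm dz)\le K$.
\item $X$ is a stationary Markov process with semigroup $e^{tL}$, and its transition density at time $\Delta$ takes values in $[K^{-1},K]$.
\end{enumerate}
The class of these models is denoted by $\mathcal M(r,K)$.
\end{ass}

Some more notation is needed. The operator norm is $\|T\|$ and the Schatten-$p$ norm is $\|T\|_{(p)}$. We put $\Re T=(T+T^*)/2$ and $\Im T=(T-T^*)/(2i)$. A \emph{root vector} of $T$ is an element of $\ker(T-z)^m$ for some $z$ and $m$, and the \emph{root space} at $z$ is the union of these kernels over $m$. The flow of a vector field $V$ is $\Phi_t^V$, and $V$ is \emph{complete} if the flow exists for all $t\in\R$. We call $V$ a \emph{Killing field} if its local flow preserves $a$. Constants hidden in $\lesssim$ depend only on $K,\gamma,\theta,r,d$ and $\Delta$.

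\section{The spectral inequality and identification}\label{sec:id}

If $X$ is a L\'evy process on $\T^d$ with characteristic exponent $\psi$, then $P$ is the Fourier multiplier $e^{\Delta\psi}$. The operator
\begin{equation}\label{eq:R}
R:=-\frac1{2\Delta}\log(PP^*)
\end{equation}
is then the multiplier $-\Re\psi(u)=u^\top au+o(|u|^2)$, on which the estimator in \cite{BT} is based. The following theorem extends this expansion to an abstract setting. Its proof is given in Section~\ref{sec:proofmain}.

\begin{thm}\label{thm:main}
Let $S\ge0$ be a self-adjoint operator with compact resolvent on an infinite-dimensional Hilbert space $H$, with form $\fs$, form domain $\cV$ and eigenvalues $\lambda_1\le\lambda_2\le\dots$. Let $\fk$ be a sesquilinear form on $\cV$. Suppose that for some $K,\gamma>0$ and $\theta\in[0,1)$
\begin{equation}\label{eq:hyp}
1+\lambda_j\ge j^\gamma/K,\qquad|\fk(f,g)|\le K\big(\|f\|_\theta\|g\|_1+\|f\|_1\|g\|_\theta\big).
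\end{equation}
Then $\fs+\fk$ is closed and sectorial. Let $-L$ be its operator and $P=e^{\Delta L}$. Then $PP^*$ is injective, the quadratic form $\fr$ of $R$ has the domain $\cV$, and
\begin{equation}\label{eq:main}
|\fr(f)-\fs(f)|\le C\,\tau^{-(1-\theta)/2}(\log\tau)\big(\fs(f)+\tau\|f\|^2\big)\qquad\text{for all }f\in\cV,\ \tau\ge\tau_0 .
\end{equation}
The constants $C$ and $\tau_0$ depend only on $K,\gamma,\theta$ and $\Delta$.
\end{thm}

Assumption~\ref{A} implies \eqref{eq:hyp}. So does Assumption~\ref{B}, with $\theta=r-1$, see Lemma~\ref{lem:jump}. Testing \eqref{eq:main} with rapidly oscillating functions recovers the diffusion matrix.

\begin{cor}\label{cor:a}
Grant Assumption~\ref{A} and let $m=\mu$, or grant Assumption~\ref{B} and let $m$ be the normalised Lebesgue measure. For all real $\chi,h\in C_c^\infty(M^\circ)$ we have
\begin{equation}\label{eq:formula}
\int\chi^2\,\nabla h^\top a\,\nabla h\dd m=\lim_{\omega\to\infty}\omega^{-2}\,\fr(\chi e^{i\omega h}).
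\end{equation}
In particular, in either class the law of $(X_0,X_\Delta)$ determines $a$, for every $\Delta>0$.
\end{cor}

Indeed, $\fs(\chi e^{i\omega h})=\omega^2\int\chi^2\Gamma(h,h)\dd m+\fs(\chi)$, while $\|\chi e^{i\omega h}\|$ does not depend on $\omega$. It remains to divide \eqref{eq:main} by $\omega^2$ and to let first $\omega\to\infty$ and then $\tau\to\infty$.

We turn to the drift. For a diffusion model let $\fg$ be the set of all complete smooth vector fields $V$ such that
\[
\big(\Phi^V_t(X_0),\Phi^V_t(X_\Delta)\big)\overset d=(X_0,X_\Delta)\qquad\text{for all }t\in\R .
\]
These are the continuous symmetries of the observations. The next theorem, proved in Section~\ref{sec:proofalias}, shows that they account for all aliasing.

\begin{thm}\label{thm:alias}
Let $(a,\mu,c)$ satisfy Assumption~\ref{A}.
\begin{enumerate}
\item $\fg$ is a finite-dimensional Lie algebra of Killing fields.
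\item There is a decomposition $c=c_0+V_0$ with $V_0\in\fg$ and $[c_0,V]=0$ for all $V\in\fg$.
\item A model $(a',\mu',c')$ satisfying Assumption~\ref{A} is an alias of $(a,\mu,c)$ if and only if
\[
a'=a,\qquad\mu'=\mu,\qquad c'=c_0+V\quad\text{for some }V\in\fg\text{ with }\Phi_\Delta^V=\Phi_\Delta^{V_0}.
\]
\end{enumerate}
\end{thm}

Thus two aliases arise from one and the same diffusion by superimposing two isometric flows which coincide at the sampling times. This gives a criterion which does not involve $\Delta$. Call a non-zero complete vector field a \emph{continuous symmetry} of the model if its flow preserves $a$, $\mu$ and $c$.

\begin{cor}\label{cor:sym}
Under Assumption~\ref{A}, a model without continuous symmetry is identified for every $\Delta>0$. Conversely, if $M$ is compact without boundary, a model with a continuous symmetry has infinitely many aliases for every $\Delta>0$.
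\end{cor}

\begin{examples}\hspace{1em}
\begin{enumerate}
\item Let $M=\R^d$ and $a=I$. A flow of rigid motions which preserves a probability measure consists of rotations about a point. So the model is identified unless $\mu$ is invariant under a one-parameter group of rotations.
\item Let $M=\T^d$ with constant $a$ and drift $b$. Killing fields are constant, so $\fg$ is abelian and commutes with $c$. The aliases are exactly the models with diffusion matrix $a$ and drift $b+v$, where $\Delta v\in2\pi\Z^d$ and $b(\cdot+tv)=b$ for all $t$.
\item A closed orientable surface of genus at least two has no non-zero Killing field for any metric. On such a surface every diffusion model is identified.
\end{enumerate}
\end{examples}

\section{The estimator and convergence rates}\label{sec:rates}

Suppose that we observe $X_0,X_\Delta,\dots,X_{n\Delta}$ from a model in $\mathcal M(r,K)$. Let $e_u(x)=e^{iu\cdot x}$ for $u\in\Z^d$, and let $\mathcal T_N$ be the span of the $e_u$ with $\max_i|u_i|\le N$. We set
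\[
N=\lceil n^{1/(4d)}\rceil,\qquad\tau=\frac{\log n}{20d\Delta},\qquad U=\big\lfloor\sqrt{\tau/(8K)}\big\rfloor .
\]
The transition operator is estimated by projection, as in \cite{GHR}. For $f\in\mathcal T_N$ let $\widehat Pf$ be the minimiser of smallest norm of
\[
g\mapsto\sum_{j=1}^n|f(X_{j\Delta})-g(X_{(j-1)\Delta})|^2,\qquad g\in\mathcal T_N,
\]
and let $\widehat P=0$ on $\mathcal T_N^\perp$. Fix a real $F\in C_c^\infty((-1/2,1))$ with $F(y)=y$ on $[0,1/2]$ and define
\[
\widehat R=-\frac1{2\Delta}\log\big(\widehat P\widehat P^*+e^{-2\Delta\tau}\big),\qquad
\widehat\psi(x,u)=-\tau\Re\Big(e_{-u}(x)\,\big(F(\widehat R/\tau)e_u\big)(x)\Big).
\]
Computing $\widehat\psi$ requires one singular value decomposition. It takes the place of the real part of the empirical characteristic exponent, and the regression of \cite{BT} can now be run at every point $x$. With the unit vectors $\epsilon_i$ and $\mathcal U=\{U(\epsilon_i+\epsilon_j):1\le i\le j\le d\}$ we put
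\begin{equation}\label{eq:est}
\widehat a_n(x)=\argmin_{\Sigma=\Sigma^\top,\ 0\le\Sigma\le KI}\ \sum_{u\in\mathcal U}\big(\widehat\psi(x,u)+u^\top\Sigma u\big)^2 .
\end{equation}
The loss $\|\cdot\|_{L^2}$ below is the $L^2(\T^d)$-norm of the pointwise Frobenius norm.

\begin{thm}\label{thm:upper}
Let $r\in[1,2)$ and $K\ge1$. For all sufficiently large $n$,
\[
\sup_{\mathcal M(r,K)}\mathbb E\|\widehat a_n-a\|_{L^2}\lesssim\frac{\log\log n}{(\log n)^{1-r/2}} .
\]
\end{thm}

The estimator does not depend on $r$ and thus adapts to the jump activity. The rate $(\log n)^{-(1-r/2)}$ is the one found in \cite{BT} for equidistant observations of a L\'evy process. Since L\'evy processes form a submodel, it also bounds the risk from below.

\begin{thm}\label{thm:lower}
Let $r\in[1,2)$ and let $K$ be sufficiently large, depending on $r,d,\Delta$. There is $\varepsilon_0>0$ such that
\[
\liminf_{n\to\infty}\ \inf_{\widetilde a}\ \sup_{\mathcal M(r,K)}\mathbb P\big(\|\widetilde a-a\|_{L^2}\ge\varepsilon_0(\log n)^{-(1-r/2)}\big)\ge\frac12,
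\]
where $\widetilde a$ ranges over all estimators based on $X_0,\dots,X_{n\Delta}$.
\end{thm}

Hence letting the diffusion matrix, the drift and the jumps depend on the state costs at most a factor $\log\log n$.

\section{Discussion}\label{sec:disc}

\subsection{Aliasing of the jumps}
Corollary~\ref{cor:a} does not extend to the jump measure. Let $d=1$ and $\Delta=1$, and add to a Brownian motion on $\T$ a compound Poisson process with jump measure $(1\pm\sin z)\dd z$ on $(-\pi,\pi)$. The two characteristic exponents differ by $2\int_{-\pi}^\pi e^{iuz}\sin z\dd z$. This equals $\pm2\pi i$ for $u=\pm1$ and vanishes for all other integers $u$. So the transition operators coincide, although the generators do not differ by a vector field.

\subsection{Remaining questions}
The factor $\log\log n$ stems from the constant in Lemma~\ref{lem:tri}, and we do not know whether it is necessary. The lower bound uses jumps. For continuous processes faster rates may be possible, as they are in the reversible models of \cite{GHR,Ni}. For the drift we prove identification but no rate. Degenerate diffusion matrices and jump diffusions on $\R^d$ are not covered.

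\section{Proofs of the identification results}\label{sec:proofid}

\subsection{Proof of the spectral inequality: Theorem~\ref{thm:main}}\label{sec:proofmain}

We compare both $\fs$ and $\fr$ with the real part of the diagonal of $-L$ in a basis in which $L$ is triangular. Put $\vartheta=(1-\theta)/2$. For $\tau\ge1$ let $\fs_\tau=\fs+\tau\langle\cdot,\cdot\rangle$ and $\fq_\tau=\fs_\tau+\fk$, and let $\cV_\tau$ be the space $\cV$ with the inner product $\fs_\tau$.

\emph{Step 1: The perturbation is small in a Schatten norm.} Define the bounded operator $T_\tau$ on $\cV_\tau$ by $\fs_\tau(T_\tau f,g)=\fk(f,g)$. Let $Q_j$ be the orthogonal projection in $\cV_\tau$ onto the closed span of the eigenvectors of $S$ with index at least $j$. For $f$ in its range,
\[
\|f\|_\theta^2\le(\tau+\lambda_j)^{-2\vartheta}\fs_\tau(f),\qquad\|f\|_1^2\le\fs_\tau(f).
\]
Hence $\|Q_jT_\tau Q_j\|\le2K(\tau+\lambda_j)^{-\vartheta}$. As $T_\tau-Q_jT_\tau Q_j$ has rank at most $2j-2$, the singular values of $T_\tau$ with indices $2j-1$ and $2j$ obey the same bound. Let $p$ be the smallest even integer with $p\ge\log\tau$, and take $\tau_0$ so large that $\vartheta p\ge2/\gamma$. Then
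\[
\|T_\tau\|_{(p)}^p\le2(2K)^p\sum_j(\tau+\lambda_j)^{-\vartheta p}\le2(2K)^p\,\tau^{-\vartheta p+2/\gamma}K^{2/\gamma}\sum_jj^{-2}.
\]
Since $\tau^{1/p}\le e$, we get $\|T_\tau\|_{(p)}\lesssim\tau^{-\vartheta}$. We can therefore fix $C_0$ and enlarge $\tau_0$ such that
\begin{equation}\label{eq:eta}
2(3p+1)\|T_\tau\|_{(p)}\le\eta:=C_0\tau^{-\vartheta}\log\tau\le\tfrac14\qquad\text{for }\tau\ge\tau_0 .
\end{equation}
In particular $|\fk(f)|\le\frac\eta2\fs_\tau(f)$. So $\fs+\fk$ is closed and sectorial, and $L$ has compact resolvent and generates an analytic semigroup \cite[Chapters VI and IX]{Ka}.

\emph{Step 2: A triangular basis.} The restriction $J$ of $(S+\tau)^{-1}$ to $\cV_\tau$ is self-adjoint and injective, and it lies in a Schatten class by \eqref{eq:hyp}. It satisfies $\fs_\tau(Jf,g)=\langle f,g\rangle$. Hence the restriction of $(\tau-L)^{-1}$ to $\cV_\tau$ equals $(I+T_\tau)^{-1}J$. This operator is similar to $J(I+T_\tau)^{-1}$, and $(I+T_\tau)^{-1}-I$ is compact. By Theorem~\ref{thm:keldysh}, the linear span $\cE$ of the root vectors of $L$ is dense in $\cV$, and thus in $H$.

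The eigenvalues of $-L$ lie in a sector and have no finite accumulation point. We list them with algebraic multiplicity as $z_1,z_2,\dots$ such that $\Re z_j\uparrow\infty$. The Gram--Schmidt procedure, applied to Jordan chains in this order, gives an orthonormal basis $(v_j)$ of $H$ with linear span $\cE$. Every space $\operatorname{span}(v_1,\dots,v_m)$ is $L$-invariant, and $\langle-Lv_j,v_j\rangle=z_j$. Define the self-adjoint operator $D$ by
\[
Dv_j=(\Re z_j+\tau)v_j
\]
and denote its form by $\fd$. Note that $\Re z_j+\tau=\Re\fq_\tau(v_j)\ge\tau/2$.

\emph{Step 3: Comparison of $\fs_\tau$ and $\fd$.} Fix $m$ and define $m\times m$ matrices by $G_{ij}=\fs_\tau(v_j,v_i)$, $B_{ij}=\fk(v_j,v_i)$ and $D_m=\diag(\Re z_j+\tau)$. Then $G+B$ is upper triangular with diagonal entries $z_j+\tau$. The matrix $G^{-1/2}BG^{-1/2}$ represents a compression of $T_\tau$ in an orthonormal system of $\cV_\tau$, so its Schatten norm is at most $\|T_\tau\|_{(p)}$. For
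\[
\widetilde G=D_m^{-1/2}GD_m^{-1/2},\qquad\widetilde B=D_m^{-1/2}BD_m^{-1/2}
\]
we deduce $\|\widetilde B\|_{(p)}\le\|G^{1/2}D_m^{-1/2}\|^2\|T_\tau\|_{(p)}=\|\widetilde G\|\,\|T_\tau\|_{(p)}$.

The matrix $Z=\widetilde G-I+\widetilde B$ is upper triangular with purely imaginary diagonal. Moreover, $\Im Z=\Im\widetilde B$ and $\widetilde G-I=\Re Z-\Re\widetilde B$. Lemma~\ref{lem:tri} and \eqref{eq:eta} yield
\[
\|\widetilde G-I\|\le(3p+1)\|\widetilde B\|_{(p)}\le\tfrac\eta2\|\widetilde G\| .
\]
This implies first $\|\widetilde G\|\le2$ and then $\|\widetilde G-I\|\le\eta$, uniformly in $m$. In other words, $|\fs_\tau(f)-\fd(f)|\le\eta\fd(f)$ on $\cE$. Since $\cE$ is a core for both closed forms, $\fd$ has the domain $\cV$. Using also $|\fk(f)|\le\frac\eta2\fs_\tau(f)$, we obtain
\begin{equation}\label{eq:sd}
|\fs_\tau(f)-\fd(f)|\le\eta\,\fd(f),\qquad|\Re\fq_\tau(f)-\fd(f)|\le2\eta\,\fd(f),\qquad f\in\cV .
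\end{equation}

\emph{Step 4: Comparison of $PP^*$ and $e^{-2\Delta D}$.} Put $P_\tau=e^{-\Delta\tau}P$. For $l=0,1,\dots$ let $H_l$ be the spectral subspace of $D$ for $[l,l+1)$. The space $E_l=\bigoplus_{i<l}H_i$ is finite-dimensional and $L$-invariant.

On $E_{l+1}$ we have $\Re\langle(\tau-L)f,f\rangle\le(1+2\eta)(l+1)\|f\|^2$ by \eqref{eq:sd}. Gronwall's lemma gives
\begin{equation}\label{eq:low}
\big\|(P_\tau|_{E_{l+1}})^{-1}\big\|\le e^{\Delta(1+2\eta)(l+1)} .
\end{equation}
The space $E_l^\perp$ is invariant under the adjoint semigroup. For $f\in E_l^\perp$ and $t>0$ the element $f_t=e^{t(L^*-\tau)}f$ lies in $\cV\cap E_l^\perp$ and satisfies $\frac{\mathrm d}{\mathrm dt}\|f_t\|^2=-2\Re\fq_\tau(f_t)\le-2(1-2\eta)l\|f_t\|^2$. Therefore
\begin{equation}\label{eq:high}
\|P_\tau^*f\|\le e^{-\Delta(1-2\eta)l}\|f\|,\qquad f\in E_l^\perp .
\end{equation}
Now let $f=\sum_lf_l\in H$ with $f_l\in H_l$. We use $\sum_le^{-2\Delta\eta l}\lesssim\eta^{-1}$ twice. First, by \eqref{eq:high} and the Cauchy--Schwarz inequality,
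\[
\|P_\tau^*f\|^2\le\Big(\sum_le^{-\Delta(1-2\eta)l}\|f_l\|\Big)^2\lesssim\eta^{-1}\sum_le^{-2\Delta(1-3\eta)l}\|f_l\|^2\lesssim\eta^{-1}\big\|e^{-\Delta(1-3\eta)D}f\big\|^2 .
\]
Second, $\|f_l\|^2=\langle P_\tau^*f,(P_\tau|_{E_{l+1}})^{-1}f_l\rangle$ and \eqref{eq:low} give $\|f_l\|\le e^{\Delta(1+2\eta)(l+1)}\|P_\tau^*f\|$, whence
\[
\big\|e^{-\Delta(1+3\eta)D}f\big\|^2\le\sum_le^{-2\Delta(1+3\eta)l}\|f_l\|^2\lesssim\eta^{-1}\|P_\tau^*f\|^2 .
\]
We have shown, for some constant $C_1$,
\begin{equation}\label{eq:sand}
\frac\eta{C_1}\,e^{-2\Delta(1+3\eta)D}\le P_\tau P_\tau^*\le\frac{C_1}\eta\,e^{-2\Delta(1-3\eta)D}.
\end{equation}
In particular, $PP^*$ is injective.

\emph{Step 5: Taking logarithms.} If $0\le A_1\le A_2$ are bounded and injective, then $\log(A_1+\varepsilon)\le\log(A_2+\varepsilon)$ for all $\varepsilon>0$, the logarithm being operator monotone. By monotone convergence, $-\log A_2\le-\log A_1$ holds for the quadratic forms on $H$, with the value $+\infty$ outside the form domains. We apply this to \eqref{eq:sand}, noting that $-(2\Delta)^{-1}\log(P_\tau P_\tau^*)=R+\tau$. It follows that $\fr$ and $\fd$ have the same domain and
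\[
\big|\fr(f)+\tau\|f\|^2-\fd(f)\big|\le3\eta\,\fd(f)+\frac{\log(C_1/\eta)}{2\Delta}\|f\|^2 .
\]
Since $\log(C_1/\eta)\lesssim\log\tau\lesssim\eta\tau$, this and \eqref{eq:sd} prove \eqref{eq:main}.\qed

\subsection{Proof of the classification: Theorem~\ref{thm:alias} and Corollary~\ref{cor:sym}}\label{sec:proofalias}

The operator $P$ is compact, because the semigroup is analytic and $L$ has compact resolvent. In this section a \emph{root space} means a root space of $P$ at a non-zero eigenvalue. It is finite-dimensional and invariant under $e^{tL}$. So it lies in the domain of $L$, is $L$-invariant and is spanned by root vectors of $L$. Conversely, every root vector of $L$ lies in a root space. Hence the dense space $\cE$ from Step 2 is the algebraic sum of the root spaces and \emph{depends only on $P$}. By elliptic regularity its elements are smooth on $M^\circ$, and $L$ acts on them as a differential operator.

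We first give an algebraic description of $\fg$.

\begin{lem}\label{lem:g}
A smooth vector field $V$ belongs to $\fg$ if and only if
\begin{enumerate}
\item[(a)] $V$ is tangent to $\partial M$ and $\dv_\mu V=0$, and
\item[(b)] $V$ maps $\cE$ into $\cE$, and on $\cE$ it is skew-symmetric and commutes with $P$.
\end{enumerate}
In this case $V$ is a Killing field, it preserves every root space, and $e^{tV}f=f\circ\Phi_t^V$ for $f\in\cE$.
\end{lem}

\begin{proof}
Write $\Phi_t=\Phi_t^V$. Let $V\in\fg$. Its flow consists of diffeomorphisms of $M$ which preserve $\mu$, so (a) holds. The unitary operators $f\mapsto f\circ\Phi_t$ preserve $\langle Pf,g\rangle=\mathbb E[f(X_\Delta)\bar g(X_0)]$. Thus they commute with $P$ and preserve every root space. Differentiating at $t=0$ on these finite-dimensional spaces gives (b).

Conversely, assume (a) and (b). Then $V$ preserves every root space, and $e^{tV}$ is unitary on every finite sum of root spaces. By density it extends to a unitary group $(O_t)$ on $H$ which commutes with $P$. Taking adjoints, $O_t$ commutes with $P^*$, and therefore
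\begin{equation}\label{eq:inv}
\fr(O_tf)=\fr(f),\qquad f\in\cV .
\end{equation}
Let $f\in C_c^\infty(M^\circ)$. For $|t|$ below a bound which depends only on the support of $f$, the function $f\circ\Phi_t$, extended by zero, lies in $C_c^\infty(M^\circ)$. For $g\in\cE$, integration by parts and (a) give
\[
\frac{\mathrm d}{\mathrm dt}\langle f\circ\Phi_t,O_tg\rangle=\langle V(f\circ\Phi_t),O_tg\rangle+\langle f\circ\Phi_t,VO_tg\rangle=0 .
\]
Hence $f\circ\Phi_t=O_tf$ for these $t$. Insert $f=\chi e^{i\omega h}$ into \eqref{eq:inv} and apply \eqref{eq:formula} to both sides. As the local flow preserves $\mu$, we obtain for small $|t|$
\[
\int(\chi\circ\Phi_t)^2\,\Gamma(h\circ\Phi_t,h\circ\Phi_t)\dd\mu=\int\chi^2\,\Gamma(h,h)\dd\mu=\int(\chi\circ\Phi_t)^2\,\Gamma(h,h)\circ\Phi_t\dd\mu .
\]
Differentiating at $t=0$ and using that $\chi$ is arbitrary, we find $2\Gamma(h,Vh)=V\Gamma(h,h)$ for all $h$. This is the Killing equation.

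The length of a Killing field is constant along its integral curves. By Assumption~\ref{A}(i), an integral curve on a bounded time interval therefore has limits at both ends, and by tangency to $\partial M$ it can be continued. So $V$ is complete. The identity $O_tf=f\circ\Phi_t$ now holds for all $t$ and, by density, for all $f\in H$. The flow thus preserves $\mu$ and commutes with $P$, which means $V\in\fg$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alias}]
(i) Conditions (a) and (b) are stable under linear combinations and brackets. The Killing fields of a connected Riemannian manifold form a space of dimension at most $d(d+1)/2$, see \cite[Chapter VI]{KN}.

(ii) We first show that $[c,V]\in\fg$ for $V\in\fg$. Condition (a) is stable under brackets. The flow of $V$ preserves $a$ and $\mu$, so $V$ commutes with the differential operator $\dv_\mu(a\nabla\,\cdot\,)$. Hence $[c,V]=[L,V]$ on $\cE$, and this operator preserves $\cE$ and commutes with $P$. For $f\in\cE$, the skew-symmetry of $V$ and of $\fk$ gives
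\[
\Re\langle[L,V]f,f\rangle=\Re\big(\langle LVf,f\rangle+\langle Lf,Vf\rangle\big)=-2\Re\fs(Vf,f)=-\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\fs(f\circ\Phi^V_t)=0 .
\]
So (b) holds and $[c,V]\in\fg$.

An element of $\fg$ which annihilates $\cE$ has a trivial flow and is zero. Since $\dim\fg<\infty$, there is a finite sum $E$ of root spaces on which $\fg$ acts faithfully. By skew-symmetry, $(V,W)\mapsto-\Re\tr_E(VW)$ is an inner product on $\fg$. Hence there is $V_0\in\fg$ such that $L_0:=L-V_0$ satisfies $\Re\tr_E(L_0W)=0$ for all $W\in\fg$. Put $c_0=c-V_0$. For $V,W\in\fg$ we have $[L_0,V]=[c_0,V]\in\fg$ and
\[
\Re\tr_E\big([L_0,V]W\big)=\Re\tr_E\big(L_0[V,W]\big)=0 .
\]
The choice $W=[c_0,V]$ yields $[c_0,V]=0$.

(iii) Let $(a',\mu',c')$ be an alias with generator $L'$. Then $\mu'=\mu$, both models have the same space $\cE$, and $a'=a$ by Corollary~\ref{cor:a}. So $c'-c=L'-L$ on $\cE$. Both generators preserve $\cE$ and commute with $P$, and both $\fk$ and $\fk'$ are skew-symmetric. Lemma~\ref{lem:g} shows $c'-c\in\fg$, that is, $c'=c_0+V$ with $V\in\fg$.

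Now consider any model $(a,\mu,c_0+V)$ with $V\in\fg$ which satisfies Assumption~\ref{A}. Its form differs from $\fs+\fk$ by $-\langle(V-V_0)f,g\rangle$ for $f\in\cE$ and $g\in\cV$. So $\cE$ lies in the domain of its generator, which acts there as $L_0+V$. By (ii), its transition operator $P'$ and the operator $P$ are given on each root space of $P$ by
\[
P'=e^{\Delta L_0}e^{\Delta V},\qquad P=e^{\Delta L_0}e^{\Delta V_0}.
\]
Thus $P'=P$ if and only if $f\circ\Phi^V_\Delta=f\circ\Phi_\Delta^{V_0}$ for all $f\in\cE$. Since $\cE$ is dense in $H$, this is equivalent to $\Phi^V_\Delta=\Phi^{V_0}_\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
Suppose $\fg\ne\{0\}$. Take $W=V_0$ if $V_0\ne0$, and any non-zero $W\in\fg$ otherwise. Then $[c,W]=[c_0,W]+[V_0,W]=0$, so $W$ is a continuous symmetry. A model without continuous symmetry therefore has $\fg=\{0\}$ and is identified by Theorem~\ref{thm:alias}(iii).

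If $M$ is compact without boundary, the isometries of $a^{-1}$ form a compact Lie group \cite[Chapter VI]{KN}. Those which preserve $\mu$ and $c$ form a closed subgroup. If there is a continuous symmetry, this subgroup has positive dimension and hence contains a circle. Scale the generator $W\in\fg$ of the circle such that $\Phi^W_\Delta$ is the identity. Since $W$ commutes with $L$, we have $e^{\Delta(L+jW)}=P$ on every root space. So all models $(a,\mu,c+jW)$, $j\in\Z$, are aliases.
\end{proof}

\section{Proofs of the convergence rates}\label{sec:proofrates}

\subsection{Proof of the upper bound: Theorem~\ref{thm:upper}}

We first check that Theorem~\ref{thm:main} applies. Let $H^s$ denote the Sobolev spaces on $\T^d$.

\begin{lem}\label{lem:jump}
Under Assumption~\ref{B}(i) and (ii), the form $\fk$ extends from smooth functions to $H^1$, and \eqref{eq:hyp} holds with $\gamma=2/d$, $\theta=r-1$ and a constant depending only on $K$ and $d$.
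\end{lem}

\begin{proof}
The form $\fs$ is comparable to that of the Laplacian. This gives the eigenvalue bound and, by the L\"owner--Heinz inequality, $\|f\|_{H^s}\lesssim\|f\|_s$ for $0\le s\le1$. The drift contributes at most $K\|\nabla f\|\,\|g\|$ to $|\fk(f,g)|$. The operator $\delta_z$ in \eqref{eq:jump} is a Fourier multiplier, and $|e^{iy}-1-iy|\le2|y|^r$ for $y\in\R$. Thus $\|\delta_zf\|_{H^{-1}}\le2(|z|^r\wedge1)\|f\|_{H^{r-1}}$. Moreover $\|\kappa(\cdot,z)g\|_{H^1}\lesssim\|g\|_{H^1}$. Consequently,
\[
\int\big|\langle\delta_zf,\kappa(\cdot,z)g\rangle\big|\,\nu(\mathrm dz)\lesssim\|f\|_{H^{r-1}}\|g\|_{H^1}.\qedhere
\]
\end{proof}

Put $\eta=\tau^{-(1-r/2)}\log\tau$, which has the order of the claimed rate. Throughout, $n$ is large. Since $r\ge1$, we have $\tau^{-1/2}\le\eta$.

\emph{Step 1: The error of $\widehat P$.} By Assumption~\ref{B}(iii), the stationary law $\mu$ has a density with values in $[K^{-1},K]$. Let $\Pi$ and $\Pi_\mu$ be the orthogonal projections onto $\mathcal T_N$ in $H$ and in $L^2(\mu)$. Define matrices, indexed by the frequencies of $\mathcal T_N$, by
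\[
G_{uv}=\mathbb E[\bar e_u(X_0)e_v(X_0)],\qquad Q_{uv}=\mathbb E[\bar e_u(X_0)e_v(X_\Delta)],
\]
and let $\widehat G,\widehat Q$ be the corresponding averages over the $n$ observed pairs. On $\mathcal T_N$, the matrix $G^{-1}Q$ represents $\Pi_\mu P\Pi$. If $\widehat G$ is invertible, then $\widehat G^{-1}\widehat Q$ represents $\widehat P$.

By \eqref{eq:eta}, the numerical range of $\tau_0-L$ lies in a fixed sector of half-angle less than $\pi/2$. Hence $\|P\|+\|LP\|\lesssim1$, and $\|Pf\|_{H^1}^2\lesssim\Re\langle(\tau_0-L)Pf,Pf\rangle\lesssim\|f\|^2$. The same holds for $P^*$, so $\|(I-\Pi)P\|+\|P(I-\Pi)\|\lesssim N^{-1}$. Using $\|\Pi_\mu\|\le K$ and
\[
P-\Pi_\mu P\Pi=(I-\Pi_\mu)(I-\Pi)P+\Pi_\mu P(I-\Pi),
\]
we get $\|P-\Pi_\mu P\Pi\|\lesssim n^{-1/(4d)}$.

By Doeblin's condition, the $j$-step transition laws are within $(1-K^{-1})^j$ of $\mu$ in total variation. So every entry of $\widehat G$ and $\widehat Q$ has variance $\lesssim n^{-1}$. There are $\lesssim N^{2d}\lesssim n^{1/2}$ entries. By Markov's inequality for the squared Frobenius norms, the event
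\[
\Omega_n=\big\{\|\widehat G-G\|+\|\widehat Q-Q\|\le n^{-1/8}\big\}
\]
satisfies $\mathbb P(\Omega_n^c)\lesssim n^{-1/4}$. Since $G\ge K^{-1}I$ and $\|Q\|\lesssim1$, we have $\|\widehat P-P\|\lesssim n^{-1/(8d)}$ on $\Omega_n$.

\emph{Step 2: The stochastic error.} Let $\delta=e^{-2\Delta\tau}=n^{-1/(10d)}$. On $\Omega_n$ we have $\|\widehat P\widehat P^*-PP^*\|\le\delta/2$, and thus
\[
\tfrac12(PP^*+\delta)\le\widehat P\widehat P^*+\delta\le2(PP^*+\delta).
\]
By operator monotonicity, $\widehat R$ is within $(\log2)/(2\Delta)$ of $-(2\Delta)^{-1}\log(e^{-2\Delta R}+e^{-2\Delta\tau})$ in operator norm. By the spectral theorem, the latter is within the same distance of the bounded operator $\min(R,\tau)$.

For bounded self-adjoint operators we have $\|e^{itA_1}-e^{itA_2}\|\le|t|\,\|A_1-A_2\|$, so Fourier inversion gives $\|F(A_1)-F(A_2)\|\lesssim\|A_1-A_2\|$. As $F(\min(y,1))=F(y)$, we conclude
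\begin{equation}\label{eq:stoch}
\|F(\widehat R/\tau)-F(R/\tau)\|\lesssim\tau^{-1}\qquad\text{on }\Omega_n .
\end{equation}

\emph{Step 3: The approximation error.} By Theorem~\ref{thm:main}, the form of $R+\tau$ lies between $(1-C\eta)\fs_\tau$ and $(1+C\eta)\fs_\tau$. Inversion reverses these inequalities, so $Y:=\tau(R+\tau)^{-1}$ satisfies
\begin{equation}\label{eq:res}
\|Y-\tau(S+\tau)^{-1}\|\lesssim\eta .
\end{equation}
Fix $u\in\mathcal U$. Then $u^\top a(x)u\le4KU^2\le\tau/2$, and the function $y(x)=\tau/(\tau+u^\top a(x)u)$ has Lipschitz constant $\lesssim1$. Let $f$ be Lipschitz and write $\|f\|_{\rm Lip}=\|f\|_\infty+\|\nabla f\|_\infty$. For $g\in H^1$, one integration by parts gives
\[
\fs_\tau(yfe_u,g)-\tau\langle fe_u,g\rangle=\int e_u\,\nabla(yf)^\top a\nabla\bar g\dd x-i\int e_u\dv(yfau)\,\bar g\dd x .
\]
The modulus of the right-hand side is $\lesssim\|f\|_{\rm Lip}(\|\nabla g\|+|u|\,\|g\|)\lesssim\|f\|_{\rm Lip}\,\fs_\tau(g)^{1/2}$. For $g=yfe_u-\tau(S+\tau)^{-1}(fe_u)$ the left-hand side equals $\fs_\tau(g)$. Hence $\|g\|\le\tau^{-1/2}\fs_\tau(g)^{1/2}\lesssim\tau^{-1/2}\|f\|_{\rm Lip}$. Together with \eqref{eq:res} this shows
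\[
\|(Y-y)(fe_u)\|\lesssim\eta\|f\|_{\rm Lip},
\]
where $y$ acts by multiplication. We apply this to $f=e^{isy}$ in Duhamel's formula:
\[
\big\|e^{itY}e_u-e^{ity}e_u\big\|=\Big\|\int_0^te^{i(t-s)Y}(Y-y)(e^{isy}e_u)\dd s\Big\|\lesssim\eta\,|t|(1+|t|).
\]
The function $\widetilde F(w)=F(1/w-1)$ belongs to $C_c^\infty((1/2,2))$. It satisfies $\widetilde F(Y)=F(R/\tau)$ and $\widetilde F(y(x))=u^\top a(x)u/\tau$. Integrating the last bound against the Fourier transform of $\widetilde F$, we obtain
\begin{equation}\label{eq:bias}
\big\|\tau F(R/\tau)e_u-(u^\top au)\,e_u\big\|\lesssim\eta\tau .
\end{equation}

\emph{Step 4: The regression.} By \eqref{eq:stoch} and \eqref{eq:bias}, we have $\|\widehat\psi(\cdot,u)+u^\top au\|\lesssim\eta\tau$ on $\Omega_n$ for all $u\in\mathcal U$. The map $\Sigma\mapsto(U^{-2}u^\top\Sigma u)_{u\in\mathcal U}$ is a linear isomorphism on symmetric matrices which does not depend on $U$. Since $a(x)$ is admissible in \eqref{eq:est}, the triangle inequality gives
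\[
|\widehat a_n(x)-a(x)|^2\lesssim U^{-4}\sum_{u\in\mathcal U}\big(\widehat\psi(x,u)+u^\top a(x)u\big)^2 .
\]
As $\tau\lesssim U^2$, we get $\|\widehat a_n-a\|_{L^2}\lesssim\eta$ on $\Omega_n$. The loss is bounded, so $\Omega_n^c$ contributes $\lesssim n^{-1/4}$ to the risk.\qed

\subsection{Proof of the lower bound: Theorem~\ref{thm:lower}}

We use two L\'evy processes whose exponents agree at low frequencies, following \cite{JR,BT}. Let $h$ be a real even Schwartz function on $\R$ whose Fourier transform $\mathcal Fh(t)=\int e^{itz}h(z)\dd z$ equals one on $[-1,1]$. Put $\omega^2=4\Delta^{-1}\log n$ and $\varepsilon=\omega^{r-2}$. The signed measure $\sigma(\mathrm dz)=\varepsilon\omega^3h''(\omega z)\dd z$ satisfies
\[
\int(\cos(tz)-1)\,\sigma(\mathrm dz)=-\varepsilon t^2\mathcal Fh(t/\omega),\qquad\int|z|^r\,|\sigma|(\mathrm dz)=\int|z|^r|h''(z)|\dd z .
\]
Place its positive and negative parts $\sigma^\pm$ on the first coordinate axis. Consider the two L\'evy processes on $\T^d$ with uniform initial law, $b=0$, $\kappa=1$ and
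\[
(a_0,\nu_0)=(I,\sigma^+),\qquad(a_1,\nu_1)=(I+\varepsilon\epsilon_1\epsilon_1^\top,\sigma^-).
\]
The densities of their increments are convolutions of a fixed heat kernel on $\T^d$ with probability measures. They are thus bounded above and below by constants depending only on $d$ and $\Delta$. So both models lie in $\mathcal M(r,K)$ if $K$ is large.

The characteristic exponents are real, satisfy $\psi_i(u)\le-|u|^2$, and
\[
\psi_0(u)-\psi_1(u)=\varepsilon u_1^2\big(1-\mathcal Fh(u_1/\omega)\big)=0\qquad\text{for }|u|\le\omega .
\]
By Fourier series expansion, the densities of the increments differ uniformly by at most $\sum_{|u|>\omega}e^{-\Delta|u|^2}\lesssim e^{-\Delta\omega^2/2}=n^{-2}$. The increments are i.i.d.\ and independent of $X_0$. Hence the total variation distance between the two laws of the observations is $\lesssim n^{-1}$. Since $\|a_0-a_1\|_{L^2}=\varepsilon$, every estimator has an error of at least $\varepsilon/2$ with probability at least $1/2-o(1)$ under one of the two models.\qed

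\appendix
\section{Two tools for non-self-adjoint operators}

The first tool is Keldysh's completeness theorem, see \cite[Theorem V.8.1]{GK1}.

\begin{thm}[Keldysh]\label{thm:keldysh}
Let $J$ be a self-adjoint operator in some Schatten class on a separable Hilbert space and let $C$ be compact. If $J(I+C)$ is injective, then its root vectors span a dense subspace.
\end{thm}

The second is a matrix form of Matsaev's inequality, see \cite[Chapter III]{GK2}. We need that the constant is linear in $p$ and free of the dimension. We therefore include the short classical argument, which goes back to M.~Riesz's treatment of conjugate functions.

\begin{lem}\label{lem:tri}
Let $Z$ be an upper triangular matrix with purely imaginary diagonal and let $p\ge2$ be an even integer. Then $\|\Re Z\|_{(p)}\le3p\,\|\Im Z\|_{(p)}$.
\end{lem}

\begin{proof}
Let $Z_0$ be $Z$ with its diagonal removed, and put $x=\|\Re Z_0\|_{(p)}$ and $y=\|\Im Z_0\|_{(p)}$. Then $x=\|\Re Z\|_{(p)}$. Passing to the diagonal does not increase Schatten norms, so $y\le2\|\Im Z\|_{(p)}$. Since $Z_0$ is nilpotent, $\tr(\Re Z_0+i\Im Z_0)^p=0$. In the expansion of this power one term is $\tr(\Re Z_0)^p=x^p$. H\"older's inequality for Schatten norms bounds the sum of the other terms by $(x+y)^p-x^p$. Hence $2^{1/p}x\le x+y$, which gives $x\le py/\log2\le3p\,\|\Im Z\|_{(p)}$.
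\end{proof}

\end{document}
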